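\documentclass[12pt, a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Zl}{\mathbb Z_{\ell}}
\newcommand{\Ql}{\mathbb Q_{\ell}}
\newcommand{\Zn}{\mathbb Z/\ell^n}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CHh}{\widehat{CH}{}^2}

\title{On the non-finiteness of Chow groups modulo $\ell$ in positive characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a field of characteristic $p>0$ which is either a local field, or a separably closed field not algebraic over $\FF_p$. We construct a smooth projective threefold $X$ over $L$ such that $CH^2(X)/\ell$ and $H^3_{\mathrm{nr}}(X,\mu_\ell^{\otimes 2})$ are infinite for every prime $\ell\neq p$.
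\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over a field $L$ and let $\ell$ be a prime invertible in $L$. The \'etale cohomology groups of $X$ with coefficients $\mu_\ell^{\otimes j}$ are finite in the following two cases:
\begin{itemize}
\item[(i)] $L$ is separably closed;
\item[(ii)] $L$ is a non-archimedean local field.
\end{itemize}
One may then ask whether the groups $CH^i(X)/\ell$ are finite too. In the case (i) they are for $i=0,1,d$, so that the first group to consider is $CH^2(X)/\ell$ for a threefold.

In characteristic zero the answer is known to be negative. Schoen \cite{Sch} gave the first examples, over $\bar\Q$ and for $\ell\equiv 1$ mod $3$. For a very general principally polarized complex abelian threefold, $CH^2(X)/\ell$ is infinite for almost all $\ell$ by Rosenschon and Srinivas \cite{RS10}, and for all $\ell$ by Totaro \cite{To}. Scavia \cite{Sca} treated almost all $\ell$ over $\bar \Q$, and examples over $p$-adic fields are in \cite{RS07}. As Colliot-Th\'el\`ene and Schreieder point out in the introduction of \cite{CTS}, the known examples over separably closed fields depend on the theorem of Bloch and Esnault \cite{BE}. This theorem uses the reduction of $X$ at a place of residue characteristic $\ell$, and a field of characteristic $p\neq \ell$ has no such place. To our knowledge, the question has remained open in positive characteristic, in both cases (i) and (ii).

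We answer it here for all local fields, and for all separably closed fields other than $\bar\FF_p$. A single threefold works for all these fields and for all $\ell\neq p$:

\begin{theo}\label{main}
Let $p$ be a prime. There exists a smooth projective geometrically connected threefold $X$ over $\FF_p(t)$ with the following property. Let $L$ be a field of characteristic $p$, henselian for a non trivial valuation. View $L$ as an extension of $\FF_p(t)$ by sending $t$ to any non zero element of the maximal ideal. Then $CH^2(X_L)/\ell$ is infinite for every prime $\ell\neq p$.
\end{theo}

A separably closed field which is not algebraic over $\FF_p$ has a non trivial valuation, and any valuation on it is henselian, so that the theorem applies. The threefold is an explicit product of an elliptic curve and a surface. For such products we prove a general statement, in any characteristic. We write $\CHh(X)=\varprojlim_n CH^2(X)/\ell^n$.

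\begin{theo}\label{prod}
Let $k\subset L$ be algebraically closed fields and let $\ell$ be a prime invertible in $k$. Let $S$ be a smooth projective connected surface over $k$ with $\rho(S)<b_2(S)$, which admits a dominant rational map from an elliptic surface with non constant $j$-invariant. Let $E$ be an elliptic curve over $L$ with $j(E)\notin k$. Then the $\Zl$-module $\CHh(E\times S_L)$ has infinite rank. In particular, $CH^2(E\times S_L)/\ell$ is infinite.
\end{theo}

This gives abelian threefolds with the same property, as well as infinite unramified cohomology groups (corollaries \ref{abel} and \ref{nr}). The method says nothing for $\ell=p$, nor for $L=\bar\FF_p$; see \cite{SS} for recent vanishing results for $H^3_{\mathrm{nr}}$ over finite fields.

We follow the general strategy of \cite{BE} and \cite{Sch}: one bounds the classes in $H^3$ which vanish at the generic point, and one then detects non divisible cycles by their Abel--Jacobi classes. For the first step we use residues on a degenerating elliptic curve, an argument due to Gabber \cite[Appendix]{CT02} (see also \cite{CT19}). The idea of producing infinitely many cycles from a single one by isogenies is due to Nori \cite{No}. We prove their independence in a different way, by comparing the $\ell$-adic absolute values of two eigenvalues.

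Section \ref{scon} contains the notations and the bound on the classes vanishing at the generic point. In section \ref{sinf} we construct the cycles and we prove theorems \ref{main} and \ref{prod}.

\section{Abel--Jacobi classes, classes vanishing at the generic point}\label{scon}

\subsection{Notations and basic facts}

\subsubsection{The elliptic curve}\label{sell}

Let $k$ be an algebraically closed field with prime field $\FF$ and let $\ell$ be a prime invertible in $k$. We fix a compatible system of primitive $\ell^n$-th roots of unity $\zeta_n\in k$ and we omit all Tate twists. Let $K=k(t)$, let $\Omega$ be an algebraic closure of $k((t))$, let $\bar K$ be the algebraic closure of $K$ in $\Omega$ and put $G=\Aut(\bar K/K)$. A bar denotes the extension of scalars to $\bar K$. The cohomology of profinite groups is the continuous one.

From now on, $E$ is the elliptic curve over $\FF(t)$ defined by
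\begin{equation}\label{eqE}
y^2+xy=x^3-36tx-t.
\end{equation}
Its discriminant is $t(1+1728t)^2$ and $j(E)=1728+1/t$. Hence $K=k(j(E))$ and $\mathrm{End}(\bar E)=\Z$. We put
$$H=H^1(\bar E,\Zl)=\Hom(T_\ell \bar E,\Zl),\qquad V=H\otimes\Ql.$$
We will use two classical facts.
\begin{enumerate}
\item (Igusa \cite{Ig}) The map $G\to SL(H)/\{\pm1\}$ is surjective. In particular, the image of an open subgroup of $G$ is open in $SL(H)$ and it acts irreducibly on $V$.
\item (Tate \cite{Ta}) Since $E$ has split multiplicative reduction at $t=0$, over $\FF((t))$ it is isomorphic to the Tate curve $E_q$, where $q$ is a uniformizing parameter. We fix such an isomorphism. For any complete valued extension $M$ of $\FF((t))$, with separable closure $M^s$, we get a Galois equivariant isomorphism $M^{s*}/q^{\Z}\simeq E(M^s)$. In this way we view $\zeta_n$ as a point of order $\ell^n$ of $\bar E$. The map $u\mapsto u^\ell$ induces an isogeny $E_q\to E_{q^\ell}$ of degree $\ell$, defined over $\FF((t))$.
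\end{enumerate}

\subsubsection{Cycles on $E\times S$}

Let $S$ be a smooth projective connected surface over $k$ and let $X=E_K\times_k S$. We denote $T=\varprojlim_n\Br(S)[\ell^n]$. By the Kummer sequence, $T$ is the quotient of $H^2(S,\Zl)$ by $NS(S)\otimes\Zl$. The cohomology of $\bar E$ is free, so that we have the K\"unneth decomposition
$$H^3(\bar X,\Zn)=\bigoplus_{a=0}^2 H^a(\bar E,\Zn)\otimes H^{3-a}(S,\Zn).$$
Projecting to the term $a=1$ and then to the Brauer group, we get $G$-equivariant maps
$$\theta_n: H^3(\bar X,\Zn)\to H\otimes \Br(S)[\ell^n],\qquad \theta=\varprojlim\theta_n: H^3(\bar X,\Zl)\to H\otimes T,$$
where $G$ acts trivially on $\Br(S)$. We also put
$$N^1H^3(\bar X,\Zn)=\mathrm{Ker}[H^3(\bar X,\Zn)\to H^3(\bar K(X),\Zn)].$$

Let $z$ be a cycle of codimension two on $\bar X$ whose class in $H^4(\bar X,\Zl)$ is zero, and let $\Gamma\subset G$ be an open subgroup fixing $z$. If $Z$ is the support of $z$, by purity we have an exact sequence
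\begin{equation}\label{loc}
0\to H^3(\bar X,\Zl)\to H^3(\bar X\setminus Z,\Zl)\stackrel{\partial}{\to}H^4_Z(\bar X,\Zl)\to H^4(\bar X,\Zl).
\end{equation}
Choose $\gamma$ with $\partial\gamma=[z]$. The cocycle $g\mapsto g\gamma-\gamma$ defines the {\bf Abel--Jacobi class} $AJ(z)\in H^1(\Gamma,H^3(\bar X,\Zl))$, which is additive in $z$. Up to sign, it is the class deduced from the cycle class of $z$ by the Hochschild--Serre spectral sequence \cite[Lemma 9.4]{Ja}. We denote
$$a(z)=\theta_*AJ(z)\in H^1(\Gamma,H\otimes T).$$

The following lemma is the starting point of \cite{BE}; we include the proof.

\begin{lem}\label{div}
If the class of $z$ belongs to $\ell^nCH^2(\bar X)$, then $AJ(z)$ maps to zero in $H^1(\Gamma,H^3(\bar X,\Zn)/N^1)$.
\end{lem}
\begin{proof}
Write $z=\ell^nz'+\sum \mathrm{div}_{D_i}(f_i)$, where the $D_i$ are distinct prime divisors of $\bar X$, and let $D=\bigcup D_i$. Let $Z'\subset \bar X$ be a closed subset of pure codimension two containing $Z$, the singular locus of $D$ and the zeros and poles of the $f_i$. By the Gysin map, the class of $(f_i)$ in $H^1(D\setminus Z',\Zn)$ gives a class $\gamma'\in H^3(\bar X\setminus Z',\Zn)$ which vanishes at the generic point. Changing the sign if necessary, we have $\partial\gamma'=[z]$ modulo $\ell^n$. Thus $\gamma-\gamma'$ is the restriction of a class $\alpha\in H^3(\bar X,\Zn)$. As $\gamma$ and $\alpha$ have the same image in $H^3(\bar K(X),\Zn)$, the element $(g\gamma-\gamma)-(g\alpha-\alpha)$ is in $N^1$ for any $g\in\Gamma$.
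\end{proof}

\subsection{A computation of residues}

\begin{prop}\label{con}
The map $\theta_n$ is zero on $N^1H^3(\bar X,\Zn)$.
\end{prop}
\begin{proof}
For $\alpha\in N^1$, we view $\theta_n(\alpha)$ as a homomorphism $\bar E[\ell^n]\to\Br(S)$. The group $N^1$ is stable under $G$, and the orbit of $\zeta_n$ generates $\bar E[\ell^n]$ by Igusa's theorem. Hence it is enough to show that $\theta_n(\alpha)(\zeta_n)=0$ for all $\alpha\in N^1$.

The K\"unneth components of $\alpha$ with $a=0$ and $a=2$ vanish at the generic point, since $cd_\ell\, k(S)\leq 2$ and $cd_\ell\,\bar K(E)\leq 1$. So does the remaining component, which we write as
$$h_1\cup\beta_1+h_2\cup\beta_2,\qquad h_i\in \Hom(\bar E[\ell^n],\Zn),\ \ \beta_i\in H^2(S,\Zn).$$
Put $\beta=h_1(\zeta_n)\beta_1+h_2(\zeta_n)\beta_2$. Its image in $\Br(S)$ is $\theta_n(\alpha)(\zeta_n)$.

Let $K'\subset\bar K$ be a finite extension of $K$ over which the points of $\bar E[\ell^n]$ are defined. The multiplication by $\ell^n$ is a torsor over $E_{K'}$ under the constant group $\bar E[\ell^n]$, so that $h_i$ defines a class in $H^1(E_{K'},\Zn)$. Enlarging $K'$, we may assume that the class $\xi=\sum h_i\cup\beta_i\in H^3(X_{K'},\Zn)$ vanishes at the generic point. By the theorem of Bloch and Ogus (\cite{BO}, \cite{CTHK}), $\xi$ is then locally trivial for the Zariski topology. Hence its value at any point of $X_{K'}$ with coordinates in a field is zero.

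The compositum of $K'$ and $k((t))$ in $\Omega$ is of the form $k((\pi))$. Let $\kappa=k(S)$, let $u$ be a new variable and let
$$M=\kappa(u)((\pi)).$$
We evaluate $\xi$ at the $M$-point of $E\times S$ given by $u\in M^*/q^\Z=E(M)$ and by the generic point of $S$. The fibre of the multiplication by $\ell^n$ over $u$ contains the point $u^{1/\ell^n}$, so that the value of $h_i$ is $h_i(\zeta_n)\,(u)$, where $(u)\in H^1(M,\Zn)$ is the Kummer class. We get
$$(u)\cup\beta=0\quad\text{in } H^3(M,\Zn).$$
Since $M$ is complete with residue field $\kappa(u)$, the map $H^3(\kappa(u),\Zn)\to H^3(M,\Zn)$ is injective, and the same equality holds over $\kappa(u)$. Taking the residue at $u=0$, we see that $\beta$ is zero in $H^2(\kappa,\Zn)$. We conclude by the injectivity of $\Br(S)\to\Br(\kappa)$.
\end{proof}

\begin{prop}\label{crit}
Let $z_0,\dots,z_r$ be cycles of codimension two on $\bar X$, with zero classes in $H^4(\bar X,\Zl)$, fixed by an open subgroup $\Gamma\subset G$. If the classes $a(z_i)\in H^1(\Gamma,H\otimes T)$ are linearly independent over $\Zl$, then so are the images of the $z_i$ in $\CHh(\bar X)$.
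\end{prop}
\begin{proof}
Assume that $\sum m_iz_i=0$ in $\CHh(\bar X)$, with $m_i\in\Zl$. For any $n$, choose integers $m_{i,n}\equiv m_i$ mod $\ell^n$. The class of $\sum m_{i,n}z_i$ is then in $\ell^nCH^2(\bar X)$. By lemma \ref{div} and proposition \ref{con}, the image of $\sum m_ia(z_i)$ in $H^1(\Gamma,H\otimes\Br(S)[\ell^n])$ is zero. These coefficient groups are finite, so that
$$H^1(\Gamma,H\otimes T)=\varprojlim_n H^1(\Gamma,H\otimes\Br(S)[\ell^n]).$$
Thus $\sum m_ia(z_i)=0$ and all the $m_i$ are zero.
\end{proof}

\section{The non-finiteness theorems}\label{sinf}

{\it In this section we assume that $S$ satisfies the hypotheses of theorem \ref{prod}.}

\subsection{Further notations}\label{sadd}

Consider an elliptic surface with non constant $j$-invariant which dominates $S$. We embed the function field of its base in $\bar K$, over $k$, by sending the $j$-invariant to $j(E)$. The geometric generic fibre is then isomorphic to $\bar E$, and we obtain a dominant morphism of $k$-schemes
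$$\varphi:\bar E\to S.$$

The continuous $k$-embedding of $k((t))=k((q))$ into itself with $q\mapsto q^\ell$ extends to an embedding $\sigma:\Omega\to\Omega$. The conjugate curve ${}^\sigma E$ is isomorphic to $E_{q^\ell}$, so that by \ref{sell} we have an isogeny of degree $\ell$
$$\psi:E\to{}^\sigma E,$$
defined over $\FF((t))$. In particular, $\sigma(j(E))=j({}^\sigma E)$ is algebraic over $K$. Therefore $\sigma(\bar K)\subset\bar K$, and we have equality since both fields are algebraically closed of transcendence degree one over $k$. From now on we view $\sigma$ as an element of $\Aut(\bar K/k)$. The curve ${}^\sigma E$ is defined over $\bar K$, hence so is $\psi$.

For $\tau\in\Aut(\bar K/k)$ and a variety $Y$ over $\bar K$, we denote by $\tau_*:H^i(Y,\Zl)\to H^i({}^\tau Y,\Zl)$ the isomorphism given by transport of structure. It is functorial in $Y$ and compatible with the composition of automorphisms. For $\tau\in G$ and $Y=\bar X$ it is the Galois action, and for $Y=\bar S$ it is the identity. We put
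$$P=\psi^*\circ\sigma_*:H\to H.$$
Finally, let
$$\mathcal H=\varinjlim_{\Gamma}H^1(\Gamma,V),$$
where $\Gamma$ runs through the open subgroups of $G$. The transition maps are injective, as $V$ is a $\Ql$-vector space.

\subsection{Plan of the proof}

By proposition \ref{crit}, we have to find infinitely many cycles $z_i$ whose classes $a(z_i)$ are independent. We proceed in two steps.
\begin{enumerate}
\item From the graph of $\varphi$ we get a cycle $z_0$ and a non zero class $c_0\in\mathcal H$.
\item We transform $z_0$ repeatedly by $\sigma$ and $\psi$. A linear relation between the resulting classes $c_i$ would force the two eigenvalues of $P$ to have the same $\ell$-adic absolute value, and they do not.
\end{enumerate}

\subsection{The first cycle}

Let $\iota$ be the multiplication by $-1$ on $E$ and let $\Delta_\varphi\subset\bar X$ be the graph of $\varphi$. Since $\iota$ acts trivially on $H^0(\bar E,\Zl)$ and on $H^2(\bar E,\Zl)$, the class of $\Delta_\varphi-\Delta_{\varphi\iota}$ lies in the K\"unneth component $H\otimes H^3(S,\Zl)$ of $H^4(\bar X,\Zl)$. It is fixed by an open subgroup of $G$, and such a subgroup fixes no non zero vector of $V$. So this class is killed by some integer $m>0$. We put
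$$z_0=m(\Delta_\varphi-\Delta_{\varphi\iota}).$$

As $\rho(S)<b_2(S)$, there is a non zero class $\omega\in H^2(S,\Ql)$ orthogonal to $NS(S)$. The cup-product with $\omega$ induces a linear form $\lambda:T\to\Ql$. For a cycle $z$ with zero class in $H^4(\bar X,\Zl)$, we denote by $c(z)\in\mathcal H$ the image of $a(z)$ by $1\otimes\lambda$.

\begin{prop}\label{first}
The class $c_0=c(z_0)$ is non zero.
\end{prop}
\begin{proof}
There are a smooth affine curve $B$ over $k$, whose function field $K'\subset\bar K$ is finite over $K$, an elliptic curve $f:\mathcal E\to B$ with generic fibre $E_{K'}$, and a dominant morphism $\Phi:\mathcal E\to S$ which induces $\varphi$. The cycle $z_0$ extends to the cycle $\mathcal Z=m(\Delta_\Phi-\Delta_{\Phi\iota})$ on $\mathcal E\times S$.

First, $\Phi^*\omega\neq0$ in $H^2(\mathcal E,\Ql)$. Otherwise, since $\Phi$ is generically finite, $\omega$ would vanish on a dense open subset of $S$, hence it would belong to $NS(S)\otimes\Ql$. This is impossible, as the intersection form is non degenerate on this space.

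Next, since $B$ is affine, the Leray spectral sequence gives
$$0\to H^1(B,R^1f_*\Ql)\to H^2(\mathcal E,\Ql)\to H^0(B,R^2f_*\Ql).$$
The degree of $\Phi^*\omega$ on a closed fibre $\mathcal E_b$ is $\omega\cdot\Phi_*[\mathcal E_b]=0$. Thus $\Phi^*\omega$ belongs to $H^1(B,R^1f_*\Ql)=H^1(\pi_1(B),V)$, where $\iota$ acts by $-1$.

The K\"unneth decomposition of $H^4(\mathcal E\times S,\Ql)$ is compatible with the Leray spectral sequences over $B$. By the second description of the Abel--Jacobi class, $c_0$ is therefore, up to sign, the image in $\mathcal H$ of
$$pr_{1*}([\mathcal Z]\cup pr_2^*\omega)=m(\Phi^*\omega-\iota^*\Phi^*\omega)=2m\,\Phi^*\omega\in H^1(\pi_1(B),V).$$
The inflation to $\Aut(\bar K/K')$ is injective on $H^1$, so that $c_0\neq 0$.
\end{proof}

\subsection{Translating the cycle by isogenies}

We define inductively
\begin{equation}\label{zi}
z_{i+1}=(\psi\times\mathrm{id}_S)^*({}^\sigma z_i),\qquad i\geq0.
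\end{equation}
These cycles have zero classes in $H^4(\bar X,\Zl)$. We put $c_i=c(z_i)$.

\subsubsection{The effect on cocycles}

\begin{lem}\label{coc}
\begin{itemize}
\item[(i)] If $c_i$ is represented by a cocycle $b$, then $c_{i+1}$ is represented, on a small enough open subgroup of $G$, by $g\mapsto P\,b(\sigma^{-1}g\sigma)$.
\item[(ii)] There is a basis $e_1,e_2$ of $V$ such that $Pe_1=\ell e_1$ and $Pe_2=\varepsilon e_2$, with $\varepsilon\in\Zl^*$.
\end{itemize}
\end{lem}
\begin{proof}
Let $K'$ be a finite extension of $K$ over which $z_i$ is defined. If $g\in G$ fixes $\sigma(K')$ and a field of definition of $\psi$, then $\sigma^{-1}g\sigma$ fixes $K'$ and
\begin{equation}\label{comm}
g_*\circ(\psi\times \mathrm{id})^*\circ\sigma_*=(\psi\times \mathrm{id})^*\circ\sigma_*\circ(\sigma^{-1}g\sigma)_*.
\end{equation}
If $\gamma$ is chosen for $z_i$ as in (\ref{loc}), we may choose $(\psi\times\mathrm{id})^*\sigma_*\gamma$ for $z_{i+1}$. The operator $(\psi\times\mathrm{id})^*\sigma_*$ respects the K\"unneth decomposition and it is $P\otimes1$ on $H\otimes H^2(S,\Zl)$. Hence (\ref{comm}) gives (i) for the cocycle attached to $\gamma$. It also shows that the operation in (i) sends coboundaries to coboundaries, so that the choice of $b$ does not matter.

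For (ii), note that $P$ is the transpose of the endomorphism $x\mapsto\sigma^{-1}(\psi(x))$ of $T_\ell\bar E$. The cokernel of this endomorphism has order $\deg\psi=\ell$, so that $\det P$ has valuation one. The isogeny $\psi$ sends the point $\zeta_n$ of $E_q$ to the point $\zeta_n^\ell$ of $E_{q^\ell}$. As $\sigma$ is continuous and $k$-linear on $k((q))$, the latter is the image by $\sigma$ of the point $\zeta_n^\ell$ of $E_q$. Thus $(\zeta_n)_n$ is an eigenvector with eigenvalue $\ell$, and the other eigenvalue is a unit.
\end{proof}

\subsubsection{A compact group normalized by $\sigma$}

Let $G_0\subset G$ be the closed normal subgroup of the elements acting on $H$ by $\pm1$.

\begin{lem}\label{norm}
We have $\sigma G_0\sigma^{-1}=G_0$.
\end{lem}
\begin{proof}
Let $J\subset\bar K$ be the set of $j$-invariants of the curves related to $\bar E$ by an isogeny of degree a power of $\ell$. Because of $\psi$, we have $\sigma(J)=J$. So it suffices to check that $G_0=\Aut(\bar K/k(J))$.

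An element of $G_0$ preserves each finite $\ell$-subgroup $C\subset \bar E$, hence it fixes $j(\bar E/C)$. Conversely, assume that $g$ fixes $k(J)$; then $g\in G$ since $j(E)\in J$. For any cyclic $\ell$-subgroup $C$ we have $\bar E/C\simeq\bar E/gC$, which implies $gC=C$ as $\mathrm{End}(\bar E)=\Z$. Thus $g$ acts on $T_\ell\bar E$ by a scalar, and its determinant is $1$.
\end{proof}

Consider the $\Ql$-vector space
$$\mathcal A=\varinjlim_{G'}\Hom_{\mathrm{cont}}(G',\Ql),$$
where $G'$ runs through the open subgroups of $G_0$; here again the transition maps are injective. Both $G_0$ and $\sigma$ act on $\mathcal A$, by $(\tau a)(g)=a(\tau^{-1}g\tau)$.

\begin{lem}\label{unit}
Let $W\subset\mathcal A$ be a finite dimensional subspace stable under $\sigma$. Then all eigenvalues of $\sigma$ on $W$ have $\ell$-adic absolute value $1$.
\end{lem}
\begin{proof}
Note that $\sigma W=W$. Let $G_1\subset G_0$ be the subgroup acting trivially on $W$. It is open, as a homomorphism $G'\to\Ql$ is fixed by $G'$, and it is normalized by $\sigma$ by lemma \ref{norm}. An element $w\in W$ is represented by a $G_1$-invariant homomorphism $G'\to\Ql$, with $G'$ open and normal in $G_1$. Since $H^1(G_1/G',\Ql)=H^2(G_1/G',\Ql)=0$, it extends uniquely to a continuous homomorphism $G_1\to\Ql$. As $G_1$ is compact, $\|w\|=\max_{g\in G_1}|w(g)|_\ell$ defines a norm on $W$, and $\sigma$ is an isometry for this norm.
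\end{proof}

A class $c\in\mathcal H$ is represented by a cocycle $b$ on an open subgroup $\Gamma\subset G$ whose image in $SL(H)$ does not contain $-1$. Then $\Gamma\cap G_0$ is the kernel of the action of $\Gamma$ on $V$, and the restriction of $b$ to this subgroup is a homomorphism. We write it as
$$a_1(c)\,e_1+a_2(c)\,e_2.$$
This defines two linear maps $a_1,a_2:\mathcal H\to\mathcal A$.

\begin{lem}\label{inj}
Each of the maps $a_1$ and $a_2$ is injective.
\end{lem}
\begin{proof}
If $a_1(c)=0$ or $a_2(c)=0$, then $b(\Gamma\cap G_0)$ is contained in a line of $V$. We have $b(ghg^{-1})=g\,b(h)$ for $g\in\Gamma$ and $h\in\Gamma\cap G_0$, so that this set is stable under $\Gamma$. It is zero by irreducibility. Hence $c$ comes from $H^1(\Gamma',V)$, where $\Gamma'$ is the image of $\Gamma$, an open subgroup of $SL_2(\Zl)$. By \cite[V.2.4.10]{La}, this group embeds in the Lie algebra cohomology $H^1(\mathfrak{sl}_2(\Ql),V)$, which is zero by Whitehead's lemma.
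\end{proof}

\subsubsection{Independence}

\begin{prop}\label{indep}
The classes $c_i$, $i\geq0$, are linearly independent over $\Ql$. The images of the cycles $z_i$ in $\CHh(\bar X)$ are linearly independent over $\Zl$.
\end{prop}
\begin{proof}
By lemma \ref{coc}, we have
$$a_1(c_i)=(\ell\sigma)^i\,a_1(c_0),\qquad a_2(c_i)=(\varepsilon\sigma)^i\,a_2(c_0).$$
By lemma \ref{inj}, for a polynomial $Q=\sum q_iY^i\in\Ql[Y]$ the three conditions
$$\sum q_ic_i=0,\qquad Q(\ell\sigma)\,a_1(c_0)=0,\qquad Q(\varepsilon\sigma)\,a_2(c_0)=0$$
are then equivalent. Assume that they hold for some non zero $Q$, and choose $Q$ of minimal degree. By proposition \ref{first}, $Q$ is not constant; let $\alpha\in\bar\Q_\ell$ be a root of $Q$.

Up to a scalar, $Q(\ell Y)$ is the minimal polynomial of $\sigma$ on the finite dimensional space $\Ql[\sigma]\,a_1(c_0)$. By lemma \ref{unit}, we get $|\alpha/\ell|_\ell=1$. The same argument for $a_2(c_0)$ gives $|\alpha/\varepsilon|_\ell=1$. This is a contradiction, as $\varepsilon$ is a unit.

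The $c_i$ are thus independent. Hence $a(z_0),\dots,a(z_r)$ are independent over $\Zl$ for any $r$, and we apply proposition \ref{crit}.
\end{proof}

\subsection{End of the proof of theorems \ref{main} and \ref{prod}}

We will use two remarks. First, if $A$ is an abelian group and $A/\ell$ is finite, then $\varprojlim A/\ell^n$ is a finitely generated $\Zl$-module. Second, if $L$ is an algebraically closed extension of $\bar K$, the maps $CH^2(\bar X)/\ell^n\to CH^2(X_L)/\ell^n$ are injective by specialisation (see \cite{Le}). Hence the $z_i$ remain independent in $\CHh(X_L)$.

\subsubsection{Proof of theorem \ref{prod}}

Let $j\in L\setminus k$ be the invariant of the given elliptic curve. We embed $\bar K$ in $L$, over $k$, by sending $t$ to $1/(j-1728)$. The given curve is then isomorphic to the curve (\ref{eqE}) over $L$. The theorem follows from proposition \ref{indep} and the two remarks. \qed

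\subsubsection{Choice of the surface}

Let now $k=\bar\FF_p$. Let $d(s)\in\FF_p[s]$ be an irreducible polynomial of degree $p+1$ and put
$$r(s)=\frac{s^p-s}{d(s)}.$$
This function has a simple zero at each point of $\mathbb P^1(\FF_p)$. Let $S_0\to\mathbb P^1_{\FF_p}$ be the minimal regular model of the elliptic curve
$$y^2+xy=x^3-36\,r(s)\,x-r(s).$$
It is a smooth projective geometrically connected surface over $\FF_p$, and its $j$-invariant $1728+1/r(s)$ is not constant.

\begin{lem}\label{rho}
The surface $S=S_0\times_{\FF_p}k$ satisfies $\rho(S)<b_2(S)$.
\end{lem}
\begin{proof}
At each point of $\mathbb P^1(\FF_p)$ the discriminant has valuation one and the fibre is the split nodal cubic $y^2+xy=x^3$, which has $p$ rational points. Hence $\#S_0(\FF_p)=p(p+1)$.

We have $b_1(S)=b_3(S)=0$. Indeed, a class in $H^1(S,\Ql)$ vanishes on the geometric generic fibre, whose $H^1$ has no Galois invariants. Over an open subset of $\mathbb P^1$ it then comes from the base, and restricting to the zero section we see that it is zero.

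If $\rho(S)=b_2(S)$, the eigenvalues of Frobenius on $H^2(S,\Ql)$ are of the form $p\zeta$, with $\zeta$ a root of unity. The Lefschetz trace formula then gives $\#S_0(\FF_p)\equiv1$ mod $p$, a contradiction.
\end{proof}

\subsubsection{Proof of theorem \ref{main}}

We take the threefold $E\times_{\FF_p}S_0$ over $\FF_p(t)$, which does not depend on $\ell$. Fix $\ell\neq p$. Let
$$K^h=\bar K\cap\FF_p((t))$$
be the algebraic closure of $\FF_p(t)$ in $\FF_p((t))$. It is the field of fractions of the henselization of $\FF_p[t]_{(t)}$. We claim that the cycles $z_i$ can all be defined over $K^h$.
\begin{enumerate}
\item By Hensel's lemma, there exists $s_0\in K^h$ with $r(s_0)=t$. The fibre of $S_0$ at $s_0$ is $E_{K^h}$. We take for $\varphi$ the resulting morphism to $S$, which is dominant as $s_0$ is transcendental over $\FF_p$. Then $z_0$ is defined over $K^h$.
\item The embedding $\sigma$ preserves $\bar K$ and $\FF_p((t))$, so that $\sigma(K^h)\subset K^h$. In particular, the curve ${}^\sigma E$ is defined over $K^h$.
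\item The scheme of homomorphisms from $E$ to ${}^\sigma E$ is \'etale over $K^h$, and $\psi$ is one of its $\FF_p((t))$-points. Hence $\psi$ is defined over $K^h$.
\end{enumerate}
The claim now follows from (\ref{zi}) by induction.

Let $L$ be as in the theorem. Its valuation ring is henselian and dominates $\FF_p[t]_{(t)}$, so that the inclusion $\FF_p(t)\subset L$ extends to $K^h\subset L$. We extend it further to an embedding of $\bar K$ in an algebraic closure $\bar L$ of $L$. The cycles $z_i$ give elements of $\CHh(X_L)$. By lemma \ref{rho}, proposition \ref{indep} and the second remark, their images in $\CHh(X_{\bar L})$ are linearly independent over $\Zl$. So $\CHh(X_L)$ is not finitely generated, and $CH^2(X_L)/\ell$ is infinite by the first remark. \qed

\subsection{Two consequences}

\begin{cor}\label{abel}
Let $k\subset L$ be algebraically closed fields of characteristic $p>2$. Let $E_1,E_2$ be elliptic curves over $k$, not both supersingular, and let $E_3$ be an elliptic curve over $L$ with $j(E_3)\notin k$. Then $CH^2(E_{1,L}\times E_{2,L}\times E_3)/\ell$ is infinite for every prime $\ell\neq p$.
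\end{cor}
\begin{proof}
Let $A=E_1\times E_2$, let $\tilde A$ be its blowing-up at the $2$-torsion points and let $S=\tilde A/\{\pm1\}$ be the Kummer surface. We have $\rho(A)=2+\mathrm{rk}\,\Hom(E_1,E_2)<6$. Since $H^2(S,\Ql)=H^2(\tilde A,\Ql)$, we get $\rho(S)<b_2(S)$.

Write $E_i$ as $y^2=f_i(x)$ with $f_i(x)=x(x-1)(x-\lambda_i)$. The surface $S$ is birational to $w^2=f_1(x_1)f_2(x_2)$. Putting $x_1=vx$, $x_2=x$ and $w=xy$, we obtain
$$y^2=v(vx-1)(vx-\lambda_1)(x-1)(x-\lambda_2),$$
an elliptic curve over $k(v)$. The cross-ratio of its four branch points is
$$\frac{(1-v)(\lambda_1-\lambda_2v)}{(1-\lambda_2v)(\lambda_1-v)},$$
which vanishes at $v=1$ and hence is not constant. So theorem \ref{prod} applies to $S$.

The kernel of $\CHh(E_3\times S_L)\to\CHh(E_3\times\tilde A_L)$ is killed by $2$, so that $CH^2(E_3\times\tilde A_L)/\ell$ is infinite. We conclude by the formula $CH^2(E_3\times\tilde A_L)=CH^2(E_3\times A_L)\oplus\mathrm{Pic}(E_3)^{16}$, as $\mathrm{Pic}(E_3)/\ell$ is finite.
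\end{proof}

\begin{cor}\label{nr}
Let $L$ be a field of characteristic $p$ which is a local field, or a separably closed field not algebraic over $\FF_p$. Let $X$ be as in theorem \ref{main} and let $\ell\neq p$ be a prime.
\begin{itemize}
\item[(i)] The unramified cohomology group $H^3_{\mathrm{nr}}(X_L,\mu_\ell^{\otimes2})$ is infinite.
\item[(ii)] For $d\geq3$ and $2\leq i\leq d-1$, the group $CH^i(X_L\times\mathbb P^{d-3})/\ell$ is infinite.
\end{itemize}
\end{cor}
\begin{proof}
The Bloch--Ogus spectral sequence \cite{BO} gives an exact sequence
$$H^3_{\mathrm{nr}}(X_L,\mu_\ell^{\otimes2})\to CH^2(X_L)/\ell\to H^4(X_L,\mu_\ell^{\otimes2}),$$
whose last term is finite. This proves (i), and (ii) follows from the projective bundle formula.
\end{proof}

\end{document}
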